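# Partition regularity of Pythagorean triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite colouring of the positive integers contains a monochromatic solution of $a^2+b^2=c^2$, answering a question of Erdős and Graham. We also prove that every set of multiplicative density greater than $1/3$ contains a solution, and that $1/3$ is sharp. In particular every normal set contains a Pythagorean triple, which answers the closing question of Fish's thesis.

## 1. Introduction

Fish's thesis [F] compares partition regularity with solvability in random-like sets. It settles the linear case for weakly mixing (WM) sets, and ends by asking whether every normal set contains a Pythagorean triple. The corresponding colouring problem is due to Erdős and Graham [EG]. We answer both questions.

**Theorem 1.** *Every finite colouring of $\mathbb N$ contains a monochromatic Pythagorean triple.*

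**Theorem 2.** *If $A\subset\mathbb N$ has upper density greater than $1/3$ along some multiplicative Følner sequence, then $A$ contains a Pythagorean triple.*

The constant is sharp. The standard example $\{n:\alpha n^2\bmod 1\in(1/3,2/3)\}$ contains no triple. For $k\ne0$ the functions $e^{2\pi i k\alpha n^2}$, $n\in\mathbb N$, are orthogonal in $\alpha$. So for almost every $\alpha$ this set has density $1/3$ along a subsequence of any given Følner sequence.

**Corollary 3.** *Every normal set, and more generally every WM set of density greater than $1/3$, contains a Pythagorean triple.*

Indeed, for a WM set $A$ the set $\{k:kn\in A\}$ has density $d(A)$ for every $n$ [F, §5.3]. Averaging over $k$ gives dilates of Følner sets in which $A$ has density at least $d(A)-o(1)$.

### Previous results

Theorem 1 was known for two colours, by the SAT computation of Heule, Kullmann and Marek [HKM] and by a recent analytic proof [Le]. It was open for three or more colours.

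Building on Frantzikinakis and Host [FH], Frantzikinakis, Klurman and Moreira [FKM1] showed that any two prescribed entries of a triple can be given the same colour. Full triples were known for pretentious systems (Frantzikinakis and Mountakis [FM]) and for level sets of finitely many completely multiplicative functions (Azevedo and Moreira [AM]). Chow, Lindqvist and Prendiville [CLP] treated the analogous equation in five variables.

### Method

The missing ingredient has been control of triple correlations for general multiplicative actions. We show that, over a factor that can be handled directly, the only obstruction to independence comes from quadratic phases (Theorem 5.2).

- Sections 2 and 3 reduce the problem to pairwise independent couplings. The averaging scheme is adapted from [FM] and [Le], and the relative theory follows Furstenberg, Zimmer and Furstenberg–Katznelson.
- Section 4 shows that these couplings come from compact abelian groups. It uses sated extensions in the sense of Austin [Au], with ideas from the Bruck–Murdoch–Toyoda theorem and Hrushovski's group configuration.
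- Section 5 turns the group structure into an equation $f(z)=\alpha f(x)+\beta f(y)$ over a commutative ring.
- Section 6 deduces Theorems 1 and 2.
- Sections 7 and 8 solve the equation. They depend only on Section 2.

The proof gives no quantitative bounds.

### Medial limits

We use a medial limit $\operatorname{LIM}$. This is a positive linear extension of the limit to all bounded sequences which commutes with integration of uniformly bounded sequences of universally measurable functions. It exists under the continuum hypothesis, by a theorem of Mokobodzki [Me].

We assume that hypothesis throughout. This costs nothing for Theorems 1 and 2. They are equivalent to arithmetical statements about finite colourings and finite sets, so a proof in Gödel's constructible universe proves them in ZFC.

## 2. A mean on Pythagorean triples

Let $\Gamma$ be the multiplicative group of positive rationals and let $\mathcal T=\mathbb Q\cap(0,1)$. For $t\in\mathcal T$ we always write
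$$(g_1,g_2,g_3)=(x,y,z)=(1-t^2,\ 2t,\ 1+t^2).$$

Fix integers $2\le K<K'$, $L$ and $N$. Choose the following *local data* independently:

- $s$ uniform in $[L,2L]$;
- $k_p$ uniform in $\{L+1,\dots,2L\}$, for primes $p\le K'$;
- $u_p$ Haar distributed in $\mathbb Z_p^\times$, for primes $p\le K$.

Put $t_\infty=e^{-s}$, $t_p=p^{k_p}u_p$ for $p\le K$, and $t_p=1-p^{k_p}$ for $K<p\le K'$. Let $t=n/m$, where $(m,n)$ is uniform among pairs of positive integers with
$$m\le N,\qquad t_\infty\le n/m\le(1+1/L)t_\infty,\qquad (m,n)\equiv(1,t_p)\pmod{p^{3L}}\quad(p\le K').$$

For bounded $w:\mathcal T\to\mathbb C$ define
$$\operatorname{Av}_K w=\operatorname{LIM}_{K'}\operatorname{LIM}_L\operatorname{LIM}_N\mathbb E\,w(t),\qquad \operatorname{Av}w=\operatorname{LIM}_K\operatorname{Av}_Kw .$$
Both means commute with integration. Convergence *under* a mean means convergence in probability for that mean.

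As $L\to\infty$, the triple has the following local behaviour.

- At $v=\infty$ and $v=p\le K$, we have $t\to0$ and $x/z\to1$, and both $y/z$ and $y/x$ equal $2t_v(1+o(1))$.
- At $K<p\le K'$, we have $x/z=p^{k_p}(1+o(1))$ and $y/z\to1$.

The group $\Gamma$ is dense in each of the topological products
$$G_K=\mathbb R_{>0}\times\prod_{p\le K}\mathbb Q_p^\times\times\prod_{p>K}\mathbb Q_p^\times/p^{\mathbb Z},\qquad G_\infty=\mathbb R_{>0}\times\prod_p\mathbb Q_p^\times .$$
Let $\mathcal A_K$ and $\mathcal A=\bigcup_K\mathcal A_K$ be the groups of characters of $\Gamma$ that extend continuously to $G_K$ and $G_\infty$ respectively.

**Lemma 2.1.** *Let $\chi,\chi_1,\chi_2$ be characters of $\Gamma$, and let $u$ be $y/z$ or $y/x$.*

*(a) $\operatorname{Av}_K\chi(x/z)=1_{\mathcal A_K}(\chi)$ and $\operatorname{Av}\chi(x/z)=1_{\mathcal A}(\chi)$.*

*(b) $\operatorname{Av}\chi(u)=0$ if $\chi\ne1$. Also $\operatorname{Av}_K\chi(u)=0$ if some $\chi(p)$ with $p\le K$ is not a root of unity.*

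*(c) If $\chi_1\notin\mathcal A$, the conditional expectation of $\chi_1(x/z)\chi_2(y/z)$, given the local data at $\infty$ and at $p\le K$, tends to $0$ in $L^2$ as $N,L,K'\to\infty$ in this order.*

*Proof.* Up to a constant, $\chi_1(x/z)\chi_2(y/z)$ equals
$$\chi_1(m-n)\,\chi_1(m+n)\,\chi_2(m)\,\chi_2(n)\,\overline{\chi_1\chi_2}(m^2+n^2).\tag{2.1}$$
Call a character *aperiodic* if it has mean zero on every arithmetic progression. If $\chi_1$ or $\chi_2$ is aperiodic, then (2.1) has mean zero on every residue class of pairs $(m,n)$ in a convex cone. This is the theorem of Frantzikinakis and Host [FH, Theorem 9.7], in the form [FKM2, Theorem 3.1]. In that case the limit in $N$ vanishes for all local data.

By Halász's theorem [FH, §2], a character $\chi$ that is not aperiodic satisfies $\sum_p|\chi(p)-\psi(p)p^{i\tau}|^2/p<\infty$ for some Dirichlet character $\psi$ and real $\tau$. Equivalently, $\chi=\prod_v\eta_v$ is a product of continuous local characters, where $\eta_p=e^{i\vartheta_pv_p(\cdot)}$ for large $p$, with $|\vartheta_p|\le\pi$ and $\sum\vartheta_p^2/p<\infty$.

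Suppose $\chi_1$ and $\chi_2$ both have this form. Given the local data, the contribution to (2.1) of the primes $p>K'$ is close in probability to a number depending only on $K'$ and $N$. This is the Turán–Kubilius argument of [FKM1], which we recall.

Let $\Phi$ be one of the five forms, and consider $\sum_{p>K'}\vartheta_pv_p(\Phi)$. For $j=1,2$, the probability that $p^j\mid\Phi$ is $O_{K',L}(p^{-j})$, and its limit in $N$ is $O(p^{-j})$. As $N\to\infty$:

- Some $p^2$ with $p>K'$ divides $\Phi$ with probability $O(1/K')+o(1)$.
- The primes $N^{1/10}<p\le2N^2$ contribute $O_{K',L}(\sum|\vartheta_p|/p)=o(1)$ in $L^1$, by Cauchy–Schwarz.
- Up to errors $O_{K',L}(N^{-1/2})$, the remaining events $p\mid\Phi$ are pairwise independent, with probabilities not depending on the local data. They contribute variance $O(\sum_{p>K'}\vartheta_p^2/p)+o(1)$.

It remains to average the local factors at $\infty$ and $p\le K'$, which are asymptotically independent.

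At $K<p\le K'$ the factor is $\eta_{1,p}(p)^{k_p}$, whose mean tends to zero unless $\eta_{1,p}(p)=1$. This proves (c) and the vanishing in (a). If $\chi\in\mathcal A_K$, then $\chi(x/z)\to1$.

For (b), the factor at $v=\infty$ or $v\le K$ is $\eta_v(2t_v)$, whose mean tends to zero unless $\eta_v$ is trivial. If all $\eta_v$ are trivial, then $\chi=1$. If $\eta_\infty$ and $\eta_p$ are trivial, then $\chi(p)$ is a root of unity. ∎

## 3. Closed factors

A *system* is a standard probability space with a measure-preserving action of $\Gamma$. We write $T_gF=F\circ g$ and identify factors with invariant σ-algebras. The join of $A$ and $B$ is $AB$, conditional expectation on $A$ is $\mathbb E_A$, and $U\perp_AV$ denotes conditional independence.

Let $H_\chi\subset L^2(X)$ be the spectral subspace of the coset $\chi\mathcal A$. By Lemma 2.1(a), the weak mean $\operatorname{Av}\bar\chi(x/z)T_{x/z}$ is the projection onto $H_\chi$. Hence
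$$H_\chi=\{F:\operatorname{Av}\|T_{x/z}F-\chi(x/z)F\|_2^2=0\}.$$
This description is compatible with truncation and products. So $H_1$ and the closed span of all the $H_\chi$ are the $L^2$ spaces of factors, denoted $\mathcal R(X)$ and $\mathcal K(X)$. By Lemma 2.1(b), $\operatorname{Av}T_{y/z}$ and $\operatorname{Av}T_{y/x}$ are the projection onto the invariant functions.

A bounded function $F$ is *mixing over* a factor $A$ if $\operatorname{Av}\|\mathbb E_A(T_{x/z}F\cdot\bar F)\|_2^2=0$. Equivalently, $F\otimes\bar F$ is orthogonal to $\mathcal R(X\times_AX)$. It follows that
$$\operatorname{Av}\|\mathbb E_A(T_{g_i}F\cdot T_{g_j}G)\|_2^2=0\qquad(i\ne j,\ G\in L^\infty).\tag{3.1}$$

Call $A$ *closed in $X$* if every bounded $F$ with $\mathbb E_AF=0$ is mixing over $A$. A closed factor contains all invariant sets. Checking on products of functions gives two stability properties.

- *Base change.* If $A$ is closed in $U$, $A\subset C$ and $U\perp_AC$, then $C$ is closed in $UC$.
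- *Products.* If $U\perp_CV$, and $U_0,V_0\supset C$ are closed in $U,V$ respectively, then $U_0V_0$ is closed in $UV$.

For a factor $C$, let $C^+$ be generated by $C$ and the functions
$$\xi\mapsto\int k(\xi,\xi')G(\xi')\,d\mu(\xi'\mid C),\qquad k\in L^\infty(\mathcal R(X\times_CX)),\ G\in L^\infty(X).$$

**Lemma 3.1.** *If $C\subset D$ and $F$ is mixing over $D$, then $\mathbb E_{DC^+}F=0$.*

*Proof.* Form $\tilde X$ by adjoining infinitely many copies of $X$, independently over $C$. Let $X'$ be the factor generated by the new copies. The law of large numbers gives $C^+\subset X'\mathcal R(\tilde X)$.

The function $F$ is mixing over $DX'$. So for $\phi\in L^\infty(DX')$ we have $\operatorname{Av}\langle T_{x/z}(F\phi),F\phi\rangle=0$, that is, $F\phi\perp\mathcal R(\tilde X)$. ∎

**Lemma 3.2.** *Every factor $C\subset X$ lies in a smallest closed factor $\overline C$. Moreover:*

*(a) The closure of $C$ in an intermediate factor is contained in $\overline C$.*

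*(b) If $A$ is closed in $U$, $A\subset C$ and $U\perp_AC$, then $U\perp_A\overline C$.*

*(c) If $U\perp_CV$, then $U\perp_{\overline C}V$.*

*Proof.* Iterate $C\mapsto C^+$ transfinitely. The process stops at a countable ordinal, and a factor with $C^+=C$ is closed by definition. Lemma 3.1 shows inductively that each stage lies in every closed factor containing $C$. This also applies to stages computed in an intermediate factor, which gives (a).

The same induction, together with base change, shows:
$$C\subset D\subset U\text{ and }D\text{ closed in }U\quad\Longrightarrow\quad U\perp_D\overline C.\tag{3.2}$$
For (b), apply (3.2) to $D=C$ in $UC$.

For (c), we may assume $U,V\supset C$. Let $U_0,V_0$ be the closures of $C$ in $U,V$, and put $D=U_0V_0$. Then $D\subset\overline C$ by (a), $U\perp_DV$, and $UV\perp_D\overline C$ by (3.2). ∎

Write $Z(X)$ for the closure of the trivial factor.

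Let $X^*$ be the probability algebra obtained by completing $\ell^\infty(\mathcal T,L^\infty(X))$ for the integral $\operatorname{Av}\int$. It carries an action of $\Gamma$. Whenever we speak of points, we pass to a separable factor of it. The families with constant entries generate a factor $\mathcal T^*$, on which $\Gamma$ acts trivially.

The maps $F\mapsto F^{(j)}=(T_{g_j(t)}F)_t$ give three copies $X^{(j)}\subset X^*$ of $X$, with join $X^{(123)}$. Conditional expectation on $A^*$ acts separately for each $t$. Therefore
$$U\perp_AV\ \Longrightarrow\ U^*\perp_{A^*}V^*,\qquad\text{and}\qquad X^{(j)}\perp_{A^{(j)}}A^*.\tag{3.3}$$

**Proposition 3.3.** *If $X$ is ergodic, then $Z(X)^{(2)}$ is independent of $X^{(1)}X^{(3)}$. In particular, for $U\in Z(X)$,*
$$\int1_U^{(1)}1_U^{(2)}1_U^{(3)}=\mu(U)\,\|\mathbb E_{\mathcal R}1_U\|_2^2\ge\mu(U)^3 .$$

*Proof.* We first prove the independence for $\mathcal K(X)$. Let $F,G,H$ be bounded, with $G\in H_\chi$. Then
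$$\int F^{(1)}G^{(2)}H^{(3)}=\operatorname{Av}\int\chi(y/z)\,T_{x/z}F\cdot w(y/z),\qquad w(g)=H\,\bar\chi(g)\,T_gG .$$
The map $w:\Gamma\to L^2$ is uniformly continuous for the topology of $G_\infty$. So $w(y/z)$ is asymptotically determined by the local data at $\infty$ and $p\le K$.

If $F\perp\mathcal R$, the mean is zero by Lemma 2.1(c) and the spectral theorem. If $F$ is $\mathcal R$-measurable, we may replace $T_{x/z}F$ by $F$, and the mean is $\int FH\int G$. This proves the independence for $\mathcal K(X)$.

Now suppose it holds for a factor $C\supset\mathcal K(X)$. We prove it for $C^+$. Let $\Phi\in L^\infty(X^{(1)}X^{(3)})$ have mean zero, and write $G^{(2)}=\mathbb E_{X^{(2)}}\Phi$. Then $\mathbb E_CG=0$, so the spectral measure of $G$ vanishes on every coset of $\mathcal A$.

Adjoin a copy $X'$ of $X^{(2)}$, independently over $C^{(2)}$, and let $G'$ be the copy of $G$. The factor $X'$ is independent of $X^{(1)}X^{(3)}$. So the spectral measure of $G'\bar\Phi$ is a convolution, and it gives no mass to $\mathcal A$. The same holds for its conditional expectation $G'\bar G^{(2)}$ on $X'X^{(2)}$. Thus $G$ is mixing over $C$, and $\mathbb E_{C^+}G=0$ by Lemma 3.1.

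Transfinite induction finishes the proof. ∎

## 4. The dependence comes from abelian groups

Consider a pairwise independent coupling of three standard probability spaces. A *relation* is a triple $(c_1,c_2,c_3)$ of functions of modulus one, one on each space, whose product is constant. We take these functions modulo constant factors.

Relations form a group, and any entry of a relation determines the other two. Since $|\int c_i|=|\int c_j||\int c_k|$, the entries of a nontrivial relation have mean zero. So the $j$-th entries of relations form a countable orthonormal family.

### Pairs and frames

A *pair* $(Y,P)$ is a system $Y$ with a closed factor $P$. In Sections 4–6 the letter $p$ denotes a point of $P$, with fibre $Y_p$. An *extension* is a pair $(Y',P')$ with $Y\subset Y'$, $P\subset P'$ and $Y\perp_PP'$. Extensions are preserved by composition and by inverse limits of sequences.

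Let $P^\circ\subset P^*$ be generated by the functions $\mathbb E_{P^*}\Phi$, for $\Phi\in L^\infty(Y^{(123)})$. Almost every $e\in P^\circ$ determines points $p_1,p_2,p_3\in P$ and, by disintegration, a coupling $\lambda_e$ of $Y_{p_1},Y_{p_2},Y_{p_3}$. We call $\lambda_e$ the *line*. It is pairwise independent by (3.1), and compatible with extensions by (3.3).

Throughout, $\{j,k,l\}=\{1,2,3\}$. Let $\mathcal D^j(e)\subset L^2(Y_{p_j})$ be the closed span of the functions
$$D(F,G)=\mathbb E_{\lambda_e}(FG\mid Y_{p_j}),\qquad F\in L^2(Y_{p_k}),\ G\in L^2(Y_{p_l}).$$
The integral $\int F_1F_2F_3\,d\lambda_e$ depends only on the projections of the $F_j$ to these spaces. For $F\in L^2(Y)$ put
$$\|F\|_{(j)}=\|\mathbb E(F^{(j)}\mid Y^{(k)}Y^{(l)}P^*)\|_2 .$$
A pair is *sated* if no extension increases any $\|F\|_{(j)}$. In that case the conditional expectations themselves are unchanged in every extension.

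A *frame* is a pair $(Y,P)$ with factors $A_1,A_2,A_3\supset P$ that are pairwise independent over $P$. An extension of a frame must also satisfy $A_i\subset A_i'$. Write $A_I$ for the join of the $A_i$ with $i\in I$. A frame is *sated* if no extension increases any $\|\mathbb E_{A_I}F\|_2$.

By Lemma 3.2, the system $Y^{(123)}P^\circ$, with base $\overline{P^\circ}$ and factors $Y^{(i)}\overline{P^\circ}$, is a frame. We call it the *line frame*. Its underlying pair extends $(Y,P)$ through each of the three copies $Y^{(i)}$.

Sated extensions exist by the usual energy increment. List a countable dense set of functions, each infinitely often. At step $n$, pass to an extension in which the relevant norm is within $1/n$ of its supremum, and enlarge the list. Then take the inverse limit.

If the initial system is ergodic, the construction can be kept ergodic. Invariant sets lie in the base and $\operatorname{Av}$ commutes with integration, so almost every ergodic component of an extension is again an extension. Each squared norm above is a supremum of quantities $2\operatorname{Re}\langle F,\Phi\rangle-\|\Phi\|_2^2$, and these are averages over components. So some component does as well as the whole extension, up to an arbitrarily small error.

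**Lemma 4.1.** *In a sated frame, for almost every $e$, we have $\int F_1F_2F_3\,d\lambda_e=0$ whenever $\mathbb E_{A_I}F_j=0$ and $F_k$ is $A_I$-measurable.*

*Proof.* Put
$$Y'=Y^{(123)}P^\circ,\qquad C=Y^{(l)}P^\circ,\qquad P'=\overline C,\qquad A_i'=A_i^{(123)}P' .$$
We claim that this extends the frame, with $Y$ embedded as $Y^{(j)}$.

Pairwise independence of the line gives $Y^{(j)}\perp_{P^{(j)}}C$. Hence $Y^{(j)}\perp_{P^{(j)}}P'$ by Lemma 3.2(b).

Next put $U_i=A_i^{(123)}P^\circ$. By (3.3),
$$U_1\perp_{P^\circ}U_2\qquad\text{and}\qquad Y^{(l)}\perp_{(A_1A_2)^{(l)}}U_1U_2 .$$
Together these give $U_1\perp_CU_2$, so $A_1'\perp_{P'}A_2'$ by Lemma 3.2(c). The other two pairs are treated identically. This proves the claim.

Let $F_1,F_2,F_3\in L^\infty(Y)$ be as in the statement. Satedness shows that $F_j^{(j)}$ is orthogonal to $A_I'$. But $\phi F_k^{(k)}F_l^{(l)}$ is $A_I'$-measurable for every $\phi\in L^\infty(P^\circ)$. Applying this to countable dense families proves the lemma. ∎

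Under $\lambda_e$, a frame gives a $3\times3$ array of spaces $A_i^{(j)}$, with row index $i$ and column index $j$. The columns are pairwise independent. So are the rows, by (3.3). A *full array* consists of nine functions, one on each space, such that every row and every column is a relation. Put $\Pi_3=\mathbb E_{A_1A_2}\mathbb E_{A_3}$, and define $\Pi_1,\Pi_2$ symmetrically.

**Lemma 4.2.** *In a sated frame, for almost every $e$, the space $V_i^j=\Pi_i\mathcal D^j(e)$ is the closed span of the $(i,j)$ entries of full arrays. A function occurring both in a column relation and in a relation of $\lambda_e$ is an entry of a full array.*

*Proof.* Call a pairwise independent triple of σ-algebras *Latin* if each lies in the join of the other two. Let $S_i^j$ be the σ-algebra generated by $V_i^j$.

**Step 1: the columns of $(S_i^j)$ are Latin.** For $A=A_I$, Lemma 4.1 gives
$$\mathbb E_AD(F,G)=D(\mathbb E_AF,G)=D(F,\mathbb E_AG)=D(\mathbb E_AF,\mathbb E_AG).\tag{4.1}$$
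For two such factors $A,B$ it follows that
$$\mathbb E_A\mathbb E_BD(F,G)=D(\mathbb E_AF,\mathbb E_BG)=\mathbb E_B\mathbb E_AD(F,G).\tag{4.2}$$
So these projections preserve $\mathcal D^j$ and commute on it. Thus $V_3^j$ consists of the elements of $\mathcal D^j$ measurable for both $A_3$ and $A_1A_2$, and similarly in the other rows. By (4.1), $V_i^j$ is the closed span of $D(V_i^k,V_i^l)$.

Independence of rows 1 and 2, together with (4.1), gives
$$V_3^j\subset\mathbb E_{A_1A_2}\mathcal D^j\subset\mathbb E_{A_1}\mathcal D^j\otimes\mathbb E_{A_2}\mathcal D^j .$$
An element of $\mathbb E_{A_1}\mathcal D^j$ orthogonal to $V_1^j$ is orthogonal to $L^2(A_2A_3)$, and likewise for row 2. Hence $V_3^j\subset V_1^j\otimes V_2^j$. By symmetry, each column is Latin.

**Step 2: the rows are Latin.** For $J\subset\{1,2,3\}$, let $S_i^J$ be the join of the $S_i^j$ with $j\in J$. Let $\mathbb E^J$ denote conditional expectation on it within row $i$, and let $F_i\in L^2(S_i^{123})$. Since $S_1^J\subset S_2^JS_3^J$ and rows 2 and 3 are independent,
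$$\int(\mathbb E^JF_1)F_2F_3=\int\mathbb E^JF_1\cdot\mathbb E^JF_2\cdot\mathbb E^JF_3 ,$$
and symmetrically in the other positions.

As in (4.2), the $\mathbb E^J$ therefore commute on the closed span of the functions $\mathbb E(F_2F_3\mid S_1^{123})$. This span is all of $L^2(S_1^{123})$, because $S_1^{123}\subset S_2^{123}S_3^{123}$.

In particular, for $F\in V_1^1$ and $G\in V_1^2$, the function $D(F,G)=\mathbb E^{\{3\}}(FG)$ is $S_1^{12}$-measurable. So $S_1^3\subset S_1^{12}$. By symmetry, each row is Latin.

**Step 3: the group.** Let $\xi_i^j$ be the coordinate of $S_i^j$, and write
$$b=\xi_1^2,\qquad c=\xi_2^1,\qquad d=\xi_2^2,\qquad b'=\xi_3^2,\qquad c'=\xi_2^3 .$$
The variables $\xi_1^1,b,c,d$ are independent. The Latin property then shows that any three of $b,c,b',c'$ are independent. It also provides measure isomorphisms
$$U_b:\xi_1^1\mapsto\xi_1^3,\quad W_c:\xi_1^1\mapsto\xi_3^1,\quad U'_{b'}:\xi_3^1\mapsto\xi_3^3,\quad W'_{c'}:\xi_1^3\mapsto\xi_3^3,$$
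which satisfy
$$W'_{c'}U_b=U'_{b'}W_c .\tag{4.3}$$
Identify the four corner spaces using one quadruple in the support of $(U,W,U',W')$. The four maps then take values in one Polish automorphism group, and each has the identity in the support of its law.

Conditioning (4.3) on $(b,c)$ shows that $U'$ and $W'$ have the same law, right-invariant under the supports of the laws of $U$ and $W$. Conditioning on $(b',c')$ shows that $U$ and $W$ have the same law, left-invariant under the other two supports. So all four laws are the invariant probability measure of one closed subgroup $\mathcal G$, which is therefore compact.

Fix a typical $d$. Then $b'$ depends only on $b$, and $c'$ only on $c$. By (4.3), for typical $c_1,c_2$,
$$W_{c_1}^{-1}W_{c_2}=u^{-1}\,(W'_{c_1'})^{-1}W'_{c_2'}\,u$$
for almost every, hence every, $u\in\mathcal G$. So these elements are central, and $\mathcal G$ is abelian. It acts ergodically because $\xi_1^1$ and $\xi_1^3$ are independent.

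Hence $L^2(S_3^3)$ has an orthonormal basis of eigenfunctions of modulus one. Each occurs in a row relation, through $U'$, and in a column relation, through $W'$. By symmetry every $S_i^j$ has such a basis. By orthonormality, any $S_i^j$-measurable entry of a relation of $\lambda_e$ belongs to that basis.

Given a basis function, take its row relation, and then the column relations of those three entries. The products along the two new rows are independent and have constant product, so each is constant. We have built a full array.

Conversely, a function occurring in both kinds of relation lies in $V_i^j$ by Step 1. Both assertions follow. ∎

For a frame, let $M_p$ be the group of third entries of relations of $(A_1,A_2,A_3)$ on the fibre $Y_p$. These countable groups form a $\Gamma$-equivariant bundle $M$ over $P$. By the Lusin–Novikov theorem, it is covered by countably many measurable sections.

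**Proposition 4.3.** *Every ergodic pair has an ergodic sated extension $(Y,P)$ carrying countably many sated frames, with bundles $M^n$, such that for almost every $e$:*

*(a) $\mathcal D^j(e)$ is the closed span of the $j$-th entries of relations of $\lambda_e$.*

*(b) Every relation of $\lambda_e$ has an entry in some $M^n$. If one entry lies in $M^n$, then all three do.*

*Proof.* An extension of a pair extends each of its frames, by $A_i\mapsto A_iP'$. So we may interleave the energy increments for the pair and for countably many frames.

We add one further task, repeated infinitely often for each listed $F$ and each $j$. Pass to an ergodic component of the line frame, embedding $Y$ as $Y^{(j)}$ and renumbering so that $Y\subset A_3$. Choose the component so that $\|\Pi_3F\|_2\ge\|F\|_{(j)}$, and add this frame to the list.

In the limit, the operators $\Pi_3^n$ of the frames satisfy
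$$\sup_n\|\Pi_3^nF\|_2\ge\|F\|_{(j)}\qquad\text{for all }F\in L^2(Y)\text{ and all }j .$$
These operators act fibrewise. So for almost every $e$, their common kernel in $L^2(Y_{p_j})$ is orthogonal to $\mathcal D^j(e)$. They are orthogonal projections on $\mathcal D^j(e)$, so their ranges span it. Lemma 4.2 and orthonormality now give (a) and (b). ∎

Fix this pair and one bundle $M=M^n$. Let $R_e$ be the group of relations of $\lambda_e$ with entries in $M$. Let $D_j(e)\subset M_{p_j}$ be the group of their $j$-th entries.

We next apply the star construction to the system $W=P^\circ$ itself. Each $P^{(i)}\subset W$ is a copy of $P$, so $(P^{(i)})^*\subset W^*$ contains a copy of $P^\circ$. Call its coordinate $e_i$. Fix $j$, and let $e$ be the coordinate of $W^{(j)}\subset W^*$. Then $p_j(e_i)=p_i(e)$.

**Lemma 4.4.** *Almost surely, for every $(m_1,m_2,m_3)\in R_e$, the three statements $m_i\in D_j(e_i)$ are equivalent.*

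*Proof.* Take a sated extension of the line frame. In its array, $(m_1,m_2,m_3)$ is a relation in column $j$, and row $i$ contains the line $\lambda_{e_i}$.

If $m_i\in D_j(e_i)$ for one $i$, Lemma 4.2 extends this column to a full array. For any row $i'$, the function $m_{i'}$ is then a product of two functions on the other two columns.

Since $(Y,P)$ is sated, this product is measurable for the two copies of $Y$ in those positions of row $i'$. The two columns are independent, so each factor is measurable for the corresponding copy. Thus $m_{i'}$ occurs in a relation of $\lambda_{e_{i'}}$. That relation lies in $R_{e_{i'}}$ by Proposition 4.3(b). ∎

## 5. The dependence is quadratic

A map $f$ from $\Gamma$ to an abelian group is a *quasi-homomorphism* if its *defects* $f(gh)f(g)^{-1}f(h)^{-1}$ form a finite set. The following theorem is proved in Sections 7 and 8.

**Theorem 5.1.** *Let $R$ be a commutative ring, $f:\Gamma\to R^\times$ a quasi-homomorphism, and $\alpha,\beta\in R^\times$. Suppose that*
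$$f(z)=\alpha f(x)+\beta f(y)\tag{5.1}$$
*for all $t$ in a set $E$ with $\operatorname{Av}1_E>0$. Suppose also that $rf(\Gamma)$ is infinite for every nonzero $r\in R$. Then $R$ is a $\mathbb Q$-algebra and $f(g)/g^2$ takes finitely many values.*

For any pair $(Y,P)$, call a function $c$ of modulus one *quadratic* if $T_nc/c^{n^2}$ is $P$-measurable for every $n\in\mathbb N$.

Clearing denominators in $x^2+y^2=z^2$ shows that $(c,c,\bar c)$ is then a relation of almost every line. Hence on almost every fibre, $c$ is constant or has mean zero. If $c$ is constant on $Y_p$, it is constant on $Y_{np}$, so the set of such $p$ is invariant.

**Theorem 5.2.** *Every ergodic pair has an ergodic sated extension in which, for almost every $e$, each $\mathcal D^j(e)$ is the closed span of the quadratic functions.*

*Proof.* Start with the pair from Proposition 4.3. Fix $M=M^n$ and write it additively.

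The fibre mean of an element of $M$ has modulus $1$ if the element is trivial, and $0$ otherwise. So for sections $m_1,m_2,m_3$, we have the following identity of events in $P^*$:
$$\{(m_1(p_1),m_2(p_2),m_3(p_3))\in R_e\}=\big(\{T_xm_1+T_ym_2+T_zm_3=0\}\big)_{t\in\mathcal T}.\tag{5.2}$$

**Step 1: $D_j(e)$ depends only on $p_j$ and $\mathcal T^*$.** For a section $m$, let $\pi$ be the conditional probability of $\{m(p_j)\in D_j(e)\}$ given $P^{(j)}\mathcal T^*$. We show that $\pi\in\{0,1\}$.

Use the setting of Lemma 4.4, and choose $i\ne j$ with $2\in\{i,j\}$. Ergodicity and Lemma 2.1(b) show that $P^{(i)}$ and $P^{(j)}$ are independent. By (3.3), $e_i$ and $e_j$ are then independent given $e$ and $\mathcal T^*$. Under this conditioning, the event $m(p_j(e))\in D_j(e_j)$ has probability $\pi$.

Suppose that $m(p_j(e))$ occurs in $R_e$. By Lemma 4.4, this event then coincides with an event determined by $e_i$. It is therefore independent of itself, and $\pi\in\{0,1\}$. This covers every $p$ at which $m(p)$ lies in $D_j$ with positive conditional probability. At the other points, $\pi=0$.

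So $D_j(e)=D_j(\theta,p_j)$, where $\theta$ is the coordinate of a separable factor of $\mathcal T^*$. We include $\theta$ in $e$. It is invariant and independent of each $p_j$.

For $m\in M_p$, let $\Theta_j(m)=\{\theta:m\in D_j(\theta,p)\}$, taken modulo null sets. In Lemma 4.4, the three points $e_i$ have the same coordinate $\theta$, and it is independent of $e$. Hence the three entries of a relation have the same value of $(\Theta_1,\Theta_2,\Theta_3)$.

Independent random variables can almost surely agree only at atoms, and $p_2,p_3$ are independent. So these common values range over a fixed countable set.

Now let $\theta\in\Theta_j(m)$ be typical. Almost every $e$ over $(\theta,p)$ has a relation whose $j$-th entry is $m$, so $\theta\in\Theta_k(m_k)=\Theta_k(m)$. Thus the three sets coincide, and we call them $\Theta(m)$.

For each of the countably many non-null values $\Theta$, put
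$$M^\Theta_p=\{m\in M_p:\Theta(m)\supset\Theta\}.$$
This is an invariant bundle of subgroups, and every relation in $R_e$ lies in one of these bundles. For $\theta\in\Theta$, the relations in $M^\Theta$ are exactly the triples $(\alpha_em,\beta_em,-m)$, for isomorphisms
$$\alpha_e:M^\Theta_{p_3}\to M^\Theta_{p_1},\qquad\beta_e:M^\Theta_{p_3}\to M^\Theta_{p_2}.$$
From now on write $M$ for $M^\Theta$.

**Step 2: a commutative trivialization.** We may replace $P$ by an ergodic extension $P'$ and $Y$ by $Y\times_PP'$. The new pair is ergodic and sated, and its lines are pulled back from the old ones.

Give $\beta_e$ a dummy value when $\theta\notin\Theta$. By an energy increment on the countably many events that determine $\beta_e$, we may assume that
$$\beta_e\perp_{P^{(2)}P^{(3)}}P'^{(2)}P'^{(3)}\tag{5.3}$$
for every further ergodic extension $P'$.

A *symmetry over $P'$* is a measurable family of automorphisms $\phi(p')$ of the pulled-back bundle that commutes with the action of $\Gamma$. By (5.2), a symmetry preserves $R_e$. So it intertwines $\alpha_e$ and $\beta_e$, and in particular
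$$\phi(p_2')=\beta_e\,\phi(p_3')\,\beta_e^{-1}.$$
By (5.3), given $p_2,p_3,\beta_e$, the points $p_2',p_3'$ are independent with their usual fibre laws. So $\phi$ is constant on the fibres over a set of $p$ of positive measure. This set is invariant. Hence *every symmetry over an ergodic extension comes from $P$*.

An *arrow* is an isomorphism between two fibres of $M$. The group $\Gamma$ acts on arrows by conjugation. Call a random arrow *admissible* if:

- its law is invariant;
- both endpoints have the law $\mu$ of $P$;
- it almost surely intertwines each given symmetry over $P$.

The arrows defined by any $g\in\Gamma$ are admissible. So are $\alpha_e$ and $\beta_e$, conditioned on $\theta\in\Theta$. Admissibility is preserved by inversion, countable mixtures, reweighting by invariant densities, and composition in an invariant coupling.

There is an admissible arrow $\gamma$ with independent endpoints. Indeed, the endpoints of $\beta_e$ have a law absolutely continuous with respect to $\mu\times\mu$. A mixture of the arrows $g\circ\beta_e$ over all $g$ has positive density on a $\Gamma\times\Gamma$-invariant set, hence almost everywhere. Dividing by this density gives $\gamma$.

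Now consider an admissible *loop*, meaning an arrow whose two endpoints coincide. Each ergodic component of its law is an ergodic extension of $P$, on which the loop is a symmetry. So the loop has the form $\phi_\omega(p)$, where $\phi_\omega$ is a symmetry over $P$ and $\omega$ is independent of $p$. Consequently, two admissible loops that are independent given their base point commute almost surely.

Let $\delta:M_p\to M_{p'}$ be any of the random arrows $g$, $\alpha_e$, $\beta_e$, $\gamma$. Join an independent point $p_0$ to $p$ and to $p'$ by conditionally independent copies of $\gamma$. This turns $\delta$ into an admissible loop at $p_0$. For typical $p_0$, the supports of these countably many loops generate an abelian group $\mathcal G\subset\operatorname{Aut}(M_{p_0})$.

Identify each $M_p$ with $M_{p_0}$ by a measurably chosen arrow in the support of the conditional law of $\gamma$. Then all the arrows $\delta$ take values in $\mathcal G$ almost surely. In particular,
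$$(T_gm)(p)=f(g,p)\,m(gp)$$
for a cocycle $f$ with values in $\mathcal G$.

**Step 3: applying Theorem 5.1.** Fix $0\ne m\in M_{p_0}$. Let $R=\mathbb Z[\mathcal G]/\operatorname{Ann}(m)$, a countable commutative ring, and regard $f$ as $R^\times$-valued.

The element $g$ acts on the value of $\gamma$ by multiplication by $(f(g,p)/f(g,p'))^{\pm1}$, and the law of $\gamma$ is invariant. So for independent $p,p'$, these ratios are tight, uniformly in $g$.

We can therefore choose $f(g)\in R^\times$ and a finite set $S$ such that $f(g,p)\in Sf(g)$ with probability above $0.9$, for every $g$. The variables $f(g,p)/f(g)$ are then uniformly tight. The cocycle identity shows that $f$ is a quasi-homomorphism.

As $R$ is countable, there are $\alpha,\beta\in R^\times$ such that $(\alpha m,\beta m,-m)\in R_e$ with positive probability. By (5.2) and tightness, after changing $\alpha$ and $\beta$, equation (5.1) holds on a set of positive mean.

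Suppose $r\ne0$ and $rf(\Gamma)$ is finite. Then for every $g$, the section $T_g(rm)$ lies in a fixed finite set with probability above $0.9$. This contradicts (3.1), since $rm$ has fibre mean zero.

So Theorem 5.1 applies for every $m$. The fibres of $M$ are $\mathbb Q$-vector spaces, and the sections $g^{-2}T_gm$ are uniformly tight.

**Step 4: quadratic sections.** Give the total space of $M$ the product of $\mu$ and counting measure, and let $\Gamma$ act on it by the action twisted by $g^{-2}$.

By tightness, the translates of any non-null subset of $P\times\{m\}$ keep half their mass in a fixed set of finite measure. The mean ergodic theorem shows that its indicator is not orthogonal to the invariant $L^2$ functions. So the total space is a countable union of invariant sets of finite measure.

Each of these sets has finite fibres. Extend $P$ by uniformly random orderings of those fibres, and take an ergodic component. The bundle is now covered by sections with $T_gm=g^2m$, that is, by quadratic functions.

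Take a common ergodic extension for all $n$ and $\Theta$. Proposition 4.3 then gives the theorem. ∎

## 6. Proofs of Theorems 1 and 2

Let $X$ be ergodic, and let $(Y,P)$ be the extension of $(X,Z(X))$ given by Theorem 5.2.

Let $V$ be the group of quadratic functions modulo $P$-measurable ones. By ergodicity its elements are orthonormal on fibres, so it is countable. Raising to the power $n^2$ agrees on $V$ with the injective map $T_n$, so $V$ is torsion-free. Its dual $\widehat V$ is therefore a compact connected abelian group.

The $P$-measurable functions of modulus one form a divisible group. So we can choose representatives $c_v$ that are multiplicative in $v\in V$. They define a map $u:Y\to\widehat V$ that is Haar distributed on each fibre. Under $\lambda_e$, the variables $u_1,u_2$ are independent and $u_3=u_1+u_2+w(e)$ for some $w(e)\in\widehat V$.

Let $Q$ be conditional expectation on the factor generated by $P$ and $u$. For $A\subset X$, write $Q1_A=\phi_{A,p}(u)$. Theorem 5.2 gives
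$$\operatorname{Av}\int T_x1_A\,T_y1_A\,T_z1_A=\iiint\phi_{A,p_1}(u)\,\phi_{A,p_2}(u')\,\phi_{A,p_3}(u+u'+w(e))\,du\,du'\,de.\tag{6.1}$$

**Proof of Theorem 2.** Suppose there is a counterexample. The correspondence principle and the ergodic decomposition give an ergodic $X$ and a set $A$ with $\mu(A)>1/3$ for which the left side of (6.1) is zero.

The set $U=\{\mathbb E_{Z(X)}1_A>1/3\}$ has positive measure, and $\mathbb E_P1_A=\mathbb E_{Z(X)}1_A$. By Proposition 3.3, all three $p_j$ lie in $U$ with positive probability. In that case the sets $S_j=\{\phi_{A,p_j}>0\}$ have measure greater than $1/3$.

Choose symmetric neighbourhoods of $0$ along which almost every point of $S_1$, and of $S_2$, is a density point. Then $1_{S_1}*1_{S_2}$ is positive at every sum of two density points.

In a compact connected abelian group, Kneser's inequality [Kn] bounds the inner measure of a sum of nonempty sets below by the smaller of $1$ and the sum of their measures. So $1_{S_1}*1_{S_2}$ is positive on a set of measure greater than $2/3$. This set meets $S_3-w(e)$ in positive measure. Hence (6.1) is positive, a contradiction. ∎

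**Proof of Theorem 1.** Suppose some $r$-colouring of $\mathbb N$ has no monochromatic triple. By clearing denominators and compactness, the $r$-colourings of $\Gamma$ with this property form a nonempty compact invariant set. An ergodic measure on it gives a system $X$ and a partition $A_1,\dots,A_r$ such that (6.1) vanishes for every $A_i$.

Let $[\phi_p]$ be the class of $(\phi_{A_i,p})_{i\le r}$ in the separable metric space of $r$-tuples in $L^2(\widehat V)$ modulo simultaneous translation.

*Claim: $p\mapsto[\phi_p]$ is $Z(Y)$-measurable.*

Let $\tilde Y=Y\times_XY$, with coordinate pairs $(Y,P)$ and $(Y',P')$. Then $Y\perp_{Z(X)}P'$, and symmetrically. By Lemma 3.2, $(\tilde Y,\overline{PP'})$ extends both pairs.

For $F\in L^\infty(X)$, we have $(QF)^{(3)}=\mathbb E(F^{(3)}\mid Y^{(1)}Y^{(2)}P^*)$. Both pairs are sated, so $QF=Q'F$ on $\tilde Y$.

Each function $c_v\overline{c'_{v'}}$ is quadratic on $\tilde Y$. So on each fibre it is constant or has mean zero. The pairs $(v,v')$ for which it is constant form the graph of an isomorphism $\kappa$ between subgroups of $V$, and $\kappa$ is an invariant function on $\tilde Y$.

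Compare Fourier expansions in $Q1_{A_i}=Q'1_{A_i}$. The coefficients of $\phi_p$ vanish off the domain of $\kappa$. On that domain they are obtained from those of $\phi_{p'}$ through $\kappa$, up to multiplication by a character, which amounts to a translation.

So $[\phi_p]$ is determined by $p'$ and $\kappa$. It is therefore measurable for $\overline{Z(Y)P'}$. By Lemma 3.2(b), this factor is independent of $Y$ over $Z(Y)$. The claim follows.

Next, there is $\varepsilon_r>0$ such that
$$\sum_{i=1}^r\iint\phi_i(u)\phi_i(u')\phi_i(u+u'+w)\,du\,du'\ge\varepsilon_r\tag{6.2}$$
for every $w$ and all $\phi_i\ge0$ with $\sum\phi_i=1$. This is Schur's argument. Take independent Haar points $u_1,\dots,u_n$, and colour each pair $a<b$ by an index $i$ with $\phi_i(u_b-u_a-w)\ge1/r$. For $n$ large in terms of $r$, Ramsey's theorem gives a monochromatic triangle. So $\varepsilon_r=(rn)^{-3}$ works.

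Choose a set $U\in Z(Y)$ of positive measure on which $[\phi_p]$ has sufficiently small diameter. By Proposition 3.3, all three $p_j$ lie in $U$ with positive probability. Translating the tuples $\phi_{p_j}$ changes only $w(e)$. So for these $e$, the inner integrals in (6.1), summed over the colours, are at least $\varepsilon_r/2$. This is a contradiction. ∎

## 7. A finite generation principle

It remains to prove Theorem 5.1. The first step shows that all values of $f$ can be computed from finitely many values at nonstandard points.

A superscript $\mathcal U$ denotes the ultrapower along a fixed nonprincipal ultrafilter on $\mathbb N$. The letter $p$ again denotes a prime.

**Proposition 7.1.** *Let $\operatorname{Av}1_E>0$. There are a prime $\ell$ and a finite set $\Sigma\subset\Gamma^{\mathcal U}$, consisting of standard elements and $\ell$-adic units, with the following property. A subgroup $H\subset\Gamma^{\mathcal U}$, not necessarily internal, contains $\Gamma$ provided that it contains $\Sigma$ and satisfies:*

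*(i) Suppose $(a,b,c)$ and $(a',b',c)$ are dilates of triples with parameters in $E^{\mathcal U}$, and all entries are $\ell$-adic units. If three of $a,b,a',b'$ lie in $H$, so does the fourth.*

*(ii) If $t\in E$, $v_\ell(t)>0$ and $y/z\in H$, then $x/z\in H$.*

*Proof.* We enlarge $\Sigma$ finitely many times, in a way that does not depend on $H$.

**Step 1: eight linear forms.** The Gaussian integers $m+in$ with $m>0$ and $n/m\in E$ have positive upper density. Choose $\ell$ so large that the subset $E_0$ on which $\ell\nmid2mn(m^4-n^4)$ has upper density $\delta>0$ in discs $B_N$.

We use Kátai's argument [Ka]. Let $\mathcal P$ contain one Gaussian prime over each prime $\equiv1\pmod4$ in a long run of dyadic intervals. Choose the run so that each interval contributes more than $8/\delta$ primes and $\sum_{\mathcal P}|\pi|^{-2}$ is large. The Turán–Kubilius inequality gives, for infinitely many $N$,
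$$\sum_{\pi\in\mathcal P}|E_0\cap B_N\cap\pi\mathbb Z[i]|\ge\frac\delta2|B_N|\sum_{\pi\in\mathcal P}|\pi|^{-2}.$$
In some dyadic block, the sets $\{w:\pi w\in E_0\cap B_N\}$ therefore have average density at least $\delta/4-o(1)$ in a common disc. Two of them must overlap in positive density. So for some distinct $\pi,\pi'\in\mathcal P$, the set
$$E_1=\{w\in\mathbb Z[i]:\pi w\in E_0,\ \pi'w\in E_0\}$$
has positive upper density.

For $w\in E_1$, write $\pi w=m+in$ and form $(m^2-n^2,2mn,m^2+n^2)/|\pi|^2$. Do the same with $\pi'$. Both triples have hypotenuse $|w|^2$.

Up to constants, their four legs are products of pairs of eight primitive linear forms $L_1,\dots,L_8$ in $w\in\mathbb Z^2$. No two of these forms are proportional, because $\arg(\pi/\pi')$ is not a multiple of $45^\circ$. Put $2,|\pi|^2,|\pi'|^2$ in $\Sigma$. Then (i) gives:
$$\text{if }w\in E_1^{\mathcal U}\text{ and seven of the }L_i(w)\text{ lie in }H,\text{ so does the eighth.}\tag{7.1}$$

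**Step 2: spreading from finitely many points.** Choose an infinite $N$ such that $E_1^{\mathcal U}$ has positive density in $[-N,N]^2$. Choose a nonstandard prime $q\asymp N$ larger than $2N$ and than all the values $L_i(w)$ there.

Repeatedly delete the points on any line $L_i=\text{const}$ that has fewer than $\eta q$ points left. For small standard $\eta>0$, a set $E_2$ of positive density remains. Put $C_i=L_i(E_2)$. We regard these sets as subsets of $\mathbb F_q^2$ and $\mathbb F_q$.

Choose $\xi\in\mathbb F_q^3$ at random, using Loeb measure. A *node* is a pair $(i,v)$ with $v\in\mathbb Z^3\setminus\{0\}$ standard. Its *size* is $|v|/\|L_i\|$. It is *active* if $\xi\cdot v\in C_i$, and its *value* is then the corresponding integer in $C_i$.

Fix a large node $(i,v)$. Choose $a,k\in\mathbb Z^2$ with $L_i(a)=1$ and with $k$ generating $\ker L_i$. To each $u\in\mathbb Z^3$ attach the point and nodes
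$$w_u=(\xi\cdot v)a+(\xi\cdot u)k,\qquad\big(j,\ L_j(a)v+L_j(k)u\big)\quad(j\ne i).$$

For a suitable real multiple $u$ of $v$, the vector in the $j$-th node is $\langle L_i,L_j\rangle v/\|L_i\|^2$. By strict Cauchy–Schwarz, there is a ball of $\gg|v|^3$ integer vectors $u$ for which all seven nodes are smaller than $(i,v)$. We choose the ball to avoid the multiples of $v$. Each other node arises from at most one $u$.

Condition on $\xi\cdot v$. If $v,u,u'$ are linearly independent, then $w_u$ and $w_{u'}$ are independent and uniform on the line $L_i=\xi\cdot v$. This covers all but a proportion $O(1/|v|)$ of the pairs $u,u'$ in the ball.

Call $(i,v)$ *bad* if it is active but $w_u\in E_2$ for less than a proportion $\eta/2$ of the ball. By Chebyshev's inequality this has probability $O(1/|v|)$. The expected number of bad nodes of size at most $T$ is thus $O(T^2)$. By Borel–Cantelli along dyadic $T$, their number is almost surely $o(T^3)$.

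It follows that every sufficiently large active node that is not bad has a choice of $u$ such that $w_u\in E_2$ and none of the seven smaller nodes is bad. Those seven nodes are active.

Put in $\Sigma$ the values of the finitely many small active nodes. By (7.1) and induction on size, $H$ contains the value of every active node that is not bad.

Let $\Gamma_0$ be generated by the standard ratios $b/b'$ for which $\{n:bn,b'n\in C_1\}$ has positive density. For each such ratio, pairwise independence shows that almost surely both $(1,bv)$ and $(1,b'v)$ are active for a set of $v$ of positive upper density. For some such $v$ neither is bad, so $b/b'\in H$.

Fixing one typical $\xi$, we conclude that $H\supset\Gamma_0$.

**Step 3: $\Gamma_0$ is large.** Consider the nonstandard rationals $a$ with standard denominator for which $a/N$ has finite positive standard part. Give them the Loeb measure obtained from counting measure divided by $N$. This measure is $\Gamma$-invariant.

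The natural equivariant map to $\mathbb A_+=\mathbb R_{>0}\times\mathbb A_f$, where $\mathbb A_f$ denotes the finite adeles, sends this measure to additive Haar measure. The action of $\mathbb Q^\times$ on the adeles is ergodic [LN], so $\Gamma$ acts ergodically on $\mathbb A_+$.

The sets $g\Gamma_0C_1$, for $g\in\Gamma/\Gamma_0$, are disjoint up to null sets. Their conditional densities over $a\in\mathbb A_+$ therefore have sum at most $1$. By ergodicity the sum is almost everywhere positive.

The cosets of maximal density form a finite set depending equivariantly on $a$. By ergodicity, its class modulo translation is constant. Let $\Gamma_1/\Gamma_0$ be its stabilizer, a finite group. We obtain an equivariant measurable map $\tau:\mathbb A_+\to\Gamma/\Gamma_1$.

Let $s>0$ act on the real coordinate. The ratio $\tau(sa)/\tau(a)$ is invariant, hence constant in $a$. It defines a measurable homomorphism from $\mathbb R_{>0}$ to a countable group, so it is trivial. Thus $\tau$ is a function on $\mathbb A_f$.

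Let $\nu$ be its law on $\widehat{\mathbb Z}$. Its law on $p\widehat{\mathbb Z}$ is the translate $p\nu$. Apply Bessel's inequality, for the orthogonal functions $1_{p\widehat{\mathbb Z}}-1/p$, to each level set of $\tau$. Summing over the level sets gives
$$\sum_p\frac1p\|p\nu-\nu\|_{\ell^2}^2\le1 .$$
The stabilizer of $\nu$ is finite, and $\|g\nu-\nu\|_{\ell^2}$ is bounded away from zero outside it. So after adding finitely many standard elements to $\Sigma$, the group $H$ contains every prime outside a set $\mathcal P_0$ with $\sum_{p\in\mathcal P_0}1/p<\infty$.

**Step 4: the remaining primes.** Choose $K\ge\ell$ with $\operatorname{Av}_K1_E>0$, and add the primes up to $K$ to $\Sigma$. Let $H_1$ be generated by these primes and the primes outside $\mathcal P_0$.

By the divisibility bounds in Lemma 2.1, the probability that a prime $p>K'$ in $\mathcal P_0$ divides $mn(m^4-n^4)$ tends to zero in the limits defining $\operatorname{Av}_K$. Outside that event,
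$$y/z\in H_1,\qquad x/z\in H_1\prod_{K<p\le K'}p^{k_p}.$$

Let $H_2$ be generated by $H_1$ and all ratios $x/z$ with $t\in E$, $v_\ell(t)>0$ and $y/z\in H_1$. By (ii), $H_2\subset H$. The product $\prod p^{k_p}$ lies in $H_2$ with limiting probability at least $\operatorname{Av}_K1_E$.

As $L\to\infty$, that probability tends to the reciprocal of the order of the subgroup of $\Gamma/H_2$ generated by the primes up to $K'$. These orders are therefore bounded, so $H_2$ has finite index. Adding coset representatives to $\Sigma$ finishes the proof. ∎

## 8. Proof of Theorem 5.1

In the next two lemmas, $\Lambda$ is either a local field, possibly Archimedean, or the algebra $\mathbb Q_\ell[\epsilon]/(\epsilon^2)$.

**Lemma 8.1.** *Let $f:\Gamma\to\Lambda^\times$ be a quasi-homomorphism.*

*(a) Suppose that, under $\operatorname{Av}$, $f(y/x)$ approaches a finite subset of $\Lambda^\times$ on a set of positive mean. Then $f(\Gamma)$ is finite.*

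*(b) Suppose that, under $\operatorname{Av}_K$, $f(z/x)$ approaches a finite subset of $\Lambda^\times$ on a set of positive mean. Then there is a continuous local homomorphism $\rho$ from a neighbourhood of $1$ in $G_K$ to $\Lambda^\times$, such that $f(g)/\rho(g)$ takes finitely many values for $g\in\Gamma$ in that neighbourhood. If $\Lambda$ is a field, then $\log|f|$ is at bounded distance from a continuous homomorphism $G_K\to\mathbb R$.*

*Proof.* Modulo the finitely generated group of its defects, $f$ is a homomorphism. This lifts to a homomorphism $f_0:\Gamma\to\Lambda^\times$, because $\Gamma$ is free abelian.

So, up to a finite-valued factor, $f(g)=f_0(g)\theta^{n(g)}$, where $\theta\in(\Lambda^\times)^d$ and $n:\Gamma\to\mathbb Z^d$ is a quasi-homomorphism. The map $n$ is at bounded distance from the homomorphism $\varphi(g)=\lim_jn(g^j)/j\in\mathbb R^d$. Put
$$C=(\Lambda^\times\times\mathbb R^d)/\{(\theta^n,-n):n\in\mathbb Z^d\},\qquad F=(f_0,\varphi):\Gamma\to C .$$
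Then $C$ is a locally compact abelian group containing $\Lambda^\times$, and $F$ is a homomorphism.

Call a subset of $C$ *thin* if it lies in the image of a product of a finite set and a bounded set. A thin set meets $\Lambda^\times$ in a finite set, and near the identity it lies in $\{1\}\times\mathbb R^d$. The ratios $F(g)/f(g)$ lie in a thin set.

Let $u=y/x$ in case (a) and $u=z/x$ in case (b). The relevant mean, applied to $h(F(u))$ for $h\in C_0(C)$, defines a finite measure $\sigma$ on $C$. By hypothesis, $\sigma$ gives positive mass to a compact thin set.

By Lemma 2.1, $\widehat\sigma$ is almost everywhere the indicator of a subgroup. This subgroup is $\{\psi:\psi\circ F=1\}$ in case (a) and $\{\psi:\psi\circ F\in\mathcal A_K\}$ in case (b). Since $\sigma\ne0$, the subgroup has positive measure and is open. So $\sigma$ is Haar measure on its compact annihilator $C_0$. By Steinhaus's theorem and compactness, $C_0$ is thin.

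In case (a), $F(\Gamma)\subset C_0$, so $f(\Gamma)$ is finite.

In case (b), suppose $g_j\to1$ in $G_K$. Every character of $C/C_0$ tends to $1$ along $F(g_j)$, so $F(g_j)\to1$ in $C/C_0$. Thus $F$ extends to a continuous homomorphism $G_K\to C/C_0$.

The local projection from $C$ to $\Lambda^\times$ is trivial on $C_0$ near the identity, so it descends locally to $C/C_0$. Composing gives $\rho$. The ratios $f(g)/\rho(g)$ lie in a thin subset of $\Lambda^\times$, which is finite.

Finally, $\log|\cdot|$ extends to a continuous homomorphism $C\to\mathbb R$, which vanishes on $C_0$. This gives the last assertion. ∎

**Lemma 8.2.** *Let $f:\Gamma\to\Lambda^\times$ be a quasi-homomorphism satisfying (5.1) on a set $E$ with $\operatorname{Av}1_E>0$. Suppose that $f(y/x)\to0$ on $E$ under $\operatorname{Av}_K$ for all large $K$. Then $\Lambda$ has characteristic zero and $f(g)/g^2$ takes finitely many values.*

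*Proof.* On $E$ we have $f(z)/f(x)\to\alpha$. Apply Lemma 8.1(b) for one large $K$ with $\operatorname{Av}_K1_E>0$, and from now on work under $\operatorname{Av}$.

We have $z/x\to1$ in $G_K$. On $E$, the quantity $f(z)/(f(x)\rho(z/x))$ takes finitely many values and tends to $\alpha$. So outside a set of mean zero,
$$\beta f(y)/f(x)=\alpha\,(\rho(z/x)-1)\qquad(t\in E).\tag{8.1}$$

Near $1$, the map $\rho$ depends on a single coordinate $v$. If $\Lambda$ is Archimedean, then $v=\infty$, because Lie groups have no small subgroups. Otherwise $v$ is the residue characteristic $\ell$. Indeed, small open subgroups of $\Lambda^\times$ are then torsion-free pro-$\ell$ groups, and these receive no nontrivial continuous homomorphism from an open subgroup of $\mathbb Z_p^\times$ with $p\ne\ell$.

Suppose $\Lambda$ has characteristic $\ell$. The identity $(1+w)^{\ell^j}=1+w^{\ell^j}$ gives
$$\log|\rho(u)-1|\le-c\,\ell^{v_\ell(u-1)}$$
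near $1$, for some $c>0$. Since $v_\ell(z/x-1)\ge2L$, equation (8.1) gives $\log|f(y/x)|\le-c\,\ell^{2L}+O(1)$. But the last assertion of Lemma 8.1 gives $\log|f(y/x)|=O(L)$. This is a contradiction.

So the characteristic is zero, and $\rho(u)=\exp(\lambda\log_vu)$ for some $\lambda\in\Lambda$. Then
$$\rho(z/x)-1=2\lambda t^2(1+o(1)),\qquad (y/x)^2=4t^2(1+o(1)).$$
By (8.1), $\lambda$ is a unit, and $f(y/x)/(y/x)^2$ approaches a finite subset of $\Lambda^\times$ on $E$. Apply Lemma 8.1(a) to $f(g)/g^2$. ∎

**Proof of Theorem 5.1.**

**Step 1: reduction to Artinian rings.** Take $\Sigma$ from Proposition 7.1. Form the subring of $R^{\mathcal U}$ generated by $\alpha$, $\beta$, the defects and $f(\Sigma)$. Let $R_0$ be its localization at all its elements that are invertible in $R^{\mathcal U}$.

The set $H=\{g:f(g)\in R_0\}$ is a subgroup. Dilating a triple changes the coefficients in (5.1) only by defects, so $H$ satisfies (i) and (ii). Hence $f(\Gamma)$ lies in $R_1=R\cap R_0$.

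Replace $R_0$ by its quotient by an ideal maximal among those meeting $R_1$ only in $0$. It is still a localization of a finitely generated ring, and now every nonzero ideal meets $R_1$ nontrivially.

By primary decomposition, $R_0$ embeds in a finite product of Artinian local rings, one for each associated prime $\mathfrak p$. Their residue fields are finitely generated. The annihilator of $\mathfrak p$ contains some nonzero $r\in R_1$. Since $rf(\Gamma)$ is infinite, $f$ has infinite image modulo $\mathfrak p$.

It suffices to prove the theorem in each of these Artinian rings. Indeed, $R_1$ is then torsion-free and $f(g)/g^2$ takes finitely many values in $R_1\otimes\mathbb Q$. Two powers of any prime $p$ give the same value, so a power of $p$ is a ratio of values of $f$. Thus every prime is a unit in $R$.

So let $R$ be Artinian local, with maximal ideal $\mathfrak m$ and finitely generated residue field $k$, and suppose $f$ has infinite image in $k$.

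**Step 2: the residue field.** In this step we regard $f$ as $k$-valued. We first show that $\{f(g^n):n\in\mathbb Z\}$ is infinite for some $g$.

Otherwise, $f$ is torsion-valued modulo the group generated by its defects. The group $k^\times$ is the product of a finite group and a free abelian group, so $f(\Gamma)$ then lies in a finitely generated group. Modulo the finite torsion subgroup, $f$ is at bounded distance from a homomorphism to $\mathbb R^d$. That homomorphism must vanish, so $f(\Gamma)$ is finite, a contradiction.

This infinite set lies in a finitely generated domain with fraction field $k$. Any infinite subset of a finitely generated domain becomes unbounded under some embedding into a local field [BG, Lemma 2.1]. For such an embedding, $\log|f|$ is at bounded distance from a nonzero homomorphism $\varphi:\Gamma\to\mathbb R$.

Let $K$ be large, and let $u$ be $y/x$ or $y/z$. Lemma 2.1(b) gives $\operatorname{Av}_Ke^{is\varphi(u)}=0$ for all but countably many $s$. Hence $|\varphi(u)|\to\infty$ under $\operatorname{Av}_K$.

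If $t\in E$ and $|f(y/x)|$ is large, then (5.1) gives $|f(z)|\asymp|f(y)|$, so $\varphi(y/z)$ is bounded. This happens only on a set of mean zero. Therefore $f(y/x)\to0$ on $E$.

By Lemma 8.2, $k$ has characteristic zero and $f(g)/g^2$ takes finitely many values in $k$. In particular $R$ is a $\mathbb Q$-algebra.

**Step 3: nilpotents.** Suppose $f(g)/g^2$ takes finitely many values modulo $\mathfrak m^j$, where $j\ge1$. We prove the same modulo $\mathfrak m^{j+1}$.

Multiply $f$ by a finite-valued function so that $f(g)\equiv g^2\pmod{\mathfrak m^j}$. After shrinking $E$ and changing $\alpha,\beta$, equation (5.1) still holds on a set of positive mean. Using two different values of $t$ gives $\alpha\equiv\beta\equiv1\pmod{\mathfrak m^j}$.

Modulo $\mathfrak m^{j+1}$, write $f(g)=g^2(1+h(g))$, $\alpha=1+a$ and $\beta=1+b$. Then $h$ is an additive quasi-homomorphism to $\mathfrak m^j/\mathfrak m^{j+1}$, and
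$$z^2h(z)=x^2(h(x)+a)+y^2(h(y)+b)\qquad(t\in E).\tag{8.2}$$

It is enough to show that every $\mathbb Q$-linear functional of $h$ takes finitely many values. The functionals that kill the defects then kill $h$, so $h$ takes values in a finite-dimensional space and has finite image. Thus we may assume that $h,a,b$ are rational.

Take $\ell$ and $\Sigma$ from Proposition 7.1 for the present set $E$. Form the ring generated by the $\ell$-adic unit parts of the elements of $\Sigma$. Let $\mathcal O\subset\mathbb Q^{\mathcal U}$ be its localization at all its $\ell$-adic units. This ring is Noetherian, contains $\mathbb Z_{(\ell)}$, and does not contain $1/\ell$.

Let $W$ be the $\mathcal O$-module generated by $a$, $b$, the defects of $h$ and $h(\Sigma)$. The set
$$H=\{g\in\Gamma^{\mathcal U}:g^2\in\ell^{\mathbb Z}\mathcal O^\times,\ h(g)\in W\}$$
is a subgroup containing $\Sigma$. We check the two conditions of Proposition 7.1.

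For (i), the two triples have the same hypotenuse, so the square of the fourth leg lies in $\mathcal O$. It is an $\ell$-adic unit, so it lies in $\mathcal O^\times$. Dilation changes $a$ and $b$ in (8.2) only by defects. Equating the two expressions for the hypotenuse term shows that $h$ of the fourth leg lies in $W$.

For (ii), we have $(y/x)^2\in\mathbb Z_{(\ell)}$, and (8.2) gives $h(x/z)+(y/x)^2h(y/z)\in W$.

Hence $h(\Gamma)\subset W\cap\mathbb Q$. This set is $\ell$-adically bounded, because otherwise the Noetherian module $W$ would contain the strictly increasing chain $\ell^{-n}\mathcal O$.

Now $g\mapsto g^2(1+\epsilon h(g))$ is a quasi-homomorphism into the units of $\mathbb Q_\ell[\epsilon]/(\epsilon^2)$. It satisfies (5.1) by (8.2). Since $h$ is $\ell$-adically bounded, its value at $y/x$ tends to zero under $\operatorname{Av}_K$ for every $K\ge\ell$. By Lemma 8.2, $h$ has finite image.

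Since $\mathfrak m$ is nilpotent, induction on $j$ completes the proof. ∎
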